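# The critical Ising model in a magnetic field: exact free energy from a linear ODE with non-meromorphic coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a third order linear ODE whose coefficients are generalized polynomials with real exponents. We prove that its connection coefficients determine, to all orders in the coupling, the ground state energy of the massive quantum field theory of type $A_2^{(2)}$. As a first application, we compute the ground state energy of the critical Ising field theory on a circle, for every value of the magnetic field. As a second application, we prove the formula for the free energy predicted by Zamolodchikov's $E_8$ theory and Fateev's mass–coupling relation. In particular, the magnetization of the critical square lattice Ising model in a field $H\to0^+$ is asymptotic to $1.0589\ldots H^{1/15}$, with a constant given in closed form.

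## 1. Introduction

**1.1. The magnetic Ising field theory.** The spin correlations of the critical planar Ising model have the scaling limits [CHI15]
$$
S_{2n}(x_1,\dots,x_{2n})=\Big(2^{-n}\sum_{\epsilon_i=\pm1,\ \sum\epsilon_i=0}\ \prod_{i<k}|x_i-x_k|^{\epsilon_i\epsilon_k/2}\Big)^{1/2},\qquad x_i\in\mathbb C .
$$
Switch on a field $h$ in a portion of length $\Lambda$ of a cylinder of circumference $2\pi$. The partition function and the shift of the ground state energy are
$$
\Xi(\Lambda,h)=\sum_{n\ge0}\frac{h^{2n}}{(2n)!}\int_{1<|x_i|<e^\Lambda}S_{2n}\prod_i|x_i|^{-15/8}d^2x_i,\qquad
\mathcal E(h)=-\lim_{\Lambda\to\infty}\frac{\log\Xi(\Lambda,h)}{\Lambda}. \tag{1.1}
$$
This theory is expected to be integrable, and to be related to a linear ODE by the ODE/IM correspondence. Our subject is the following problem.

> **Q:** *Can $\mathcal E(h)$, and the critical isotherm of the lattice model, be computed exactly from their definitions?*

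**1.2. Description of the main results.** Throughout the paper, $\frac13<\beta<\frac49$ and $p\in\left]-\frac\beta2,\frac\beta2\right[$. Set $\mathbb J=\{\frac12,\frac32,\dots\}$, $\gamma(x)=\Gamma(x)/\Gamma(1-x)$, and
$$
\rho=\frac1{3-3\beta},\qquad c=\frac{\Gamma(\rho-\frac13)}{\Gamma(\frac23)\Gamma(\rho)},\qquad
\vartheta(x)=\arg(1+e^{i\pi(1-2\beta)}x)+\arg(1+e^{i\pi\beta}x).
$$
For $g\ge0$, the *Bethe equations* for two positive sequences $(s_j),(\bar s_j)$, $j\in\mathbb J$, are
$$
\begin{aligned}
\sum_k\vartheta(s_j/s_k)-\sum_k\vartheta\big(g/(s_j\bar s_k)\big)&=\pi(j+p),\\
\sum_k\vartheta(\bar s_j/\bar s_k)-\sum_k\vartheta\big(g/(\bar s_js_k)\big)&=\pi(j-p),
\end{aligned}
\qquad s_j\sim\bar s_j\sim(j/c)^{1/\rho}. \tag{1.2}
$$
They have a unique solution (Proposition 3.1). We put
$$
B(g)=\sum_{j,k\in\mathbb J}\vartheta\big(g/(s_j\bar s_k)\big).
$$

**Theorem 1.1.** *Let $\beta=\frac38$ and $p=\frac18$. For every real $h$ the limit (1.1) exists, and*
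$$
\mathcal E(h)=-\frac2\pi B(g),\qquad g=4\pi^2\gamma(\tfrac34)\gamma(\tfrac{13}{16})^2h^2 .
$$

Let $f(H)$ be the limit of the logarithm of the partition function per site on $\mathbb Z^2$, for the weight $\exp(K_c\sum\sigma_x\sigma_y+H\sum\sigma_x)$ with $K_c$ critical. Recall that at $H=0$ one has $\langle\sigma_0\sigma_x\rangle\sim C_\sigma^2|x|^{-1/4}$, where $C_\sigma^2=2^{5/24}e^{3\zeta'(-1)}$ [Wu66, CHI15].

**Theorem 1.2.** *As $H\to0^+$, we have $f(H)-f(0)\sim\mathcal A\,(C_\sigma H)^{16/15}$, where*
$$
\mathcal A=\frac{\sin\frac\pi5}{\sqrt3\,\sin\frac{8\pi}{15}}\left(\frac{\Gamma(\frac15)}{\Gamma(\frac23)\Gamma(\frac8{15})}\right)^2\Big(4\pi^2\gamma(\tfrac34)\gamma(\tfrac{13}{16})^2\Big)^{8/15}=1.1977\ldots
$$
*The magnetization satisfies $f'(H)\sim\frac{16}{15}\mathcal A\,C_\sigma^{16/15}H^{1/15}$.*

**1.3. The method.** Both theorems follow from a massive ODE/IM correspondence for general $(\beta,p)$, Theorem 5.4. The ground state is encoded by a Laurent series in a spectral parameter. The right-moving fields determine its positive modes in terms of its negative modes, and the left-moving fields do the converse.

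We show that each of these two relations is characterized by its analytic properties in $p$. We then realize the same relation by deforming an ODE with infinitely many irrational powers, of the kind studied by G. Cotti, D. Guzzetti and D. Masoero [CGM23]. A Levinson type estimate leads from the ODE to (1.2). Finally, the Lee–Yang theorem takes us from power series to all values of $h$.

**1.4. Some historical remarks.** A.B. Zamolodchikov [Za89] proposed that the theory (1.1) has eight particles, with masses governed by $E_8$. V. Fateev [Fa94] used the conjectural scattering matrix to predict the lightest mass $m_1=4.4049\ldots|h|^{8/15}$ and the energy density $-m_1^2/(16\sqrt3\cos\frac\pi{30}\sin\frac\pi5)$. This density equals $-\mathcal A|h|^{16/15}$. The link with $A_2^{(2)}$ is due to F. Smirnov [Sm91].

The undeformed third order ODE was found by P. Dorey and R. Tateo [DT00]. A massive version, based on the Tzitzéica equation, was proposed in [DFNT13] following [LZ10]. These works do not derive the Bethe equations from (1.1).

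On the rigorous side, the magnetization field is constructed in [CGN15], the exponent $1/15$ is proved in [CGN14], and the existence of an amplitude is proved in [CJN22]. To our knowledge its value had not been established. Our results concern the ground state only. We do not prove the particle spectrum, nor the equivalence of (1.2) with the $E_8$ thermodynamic Bethe ansatz.

Several tools are borrowed:

- Uniqueness by analyticity in $p$ is used for the conformal vacuum in [BLZ01].
- Ordered exponentials are identified with the universal $R$-matrix in [BLZ99, BHK02], and related to light-cone evolution in [RT11].
- The reality argument in Proposition 2.5 follows [DDT01].
- Section 3.1 adapts the analysis of Voros' iteration in [Av04].
- Lemma 4.1 follows the apparent singularity method of [TV95].

**1.5. Structure of the paper.** Section 2 contains the uniqueness theorem and the study of the ODE. Section 3 treats the Bethe equations. Section 4 proves algebraic identities for transfer matrices, and Section 5 applies them to vertex operators. Theorems 1.1 and 1.2 are proved in Section 6.

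## 2. A uniqueness theorem, and an ODE with non-meromorphic coefficients

### 2.1. Notations and admissible families

Set $q=e^{i\pi\beta}$, $\eta=-q$, $z=e^{-2\pi ip}$. We call $(\beta,p)$ *generic* if $q$ and $z$ are algebraically independent over $\mathbb Q$. Write $A^{[k]}(s)=A(\eta^ks)$, and
$$
\mathcal T_z[A]=z\frac{A^{[-2]}}{A}+\frac{A^{[2]}A^{[-1]}}{A\,A^{[1]}}+z^{-1}\frac{A^{[3]}}{A^{[1]}} .
$$
The *modes* $a_m,b_m$ of $A$ are defined by
$$
A=\mathrm{const}\cdot\exp\Big(-\sum_{m\ge1}\frac{a_ms^m+b_ms^{-m}}m\Big).
$$
We give $b_m$ the weight $m$, and complete with respect to the weight.

The linearization of $\mathcal T_z$ at $A=1$ multiplies $s^n$ by $(\eta^{-2n}-1)z^{-1}(z-\eta^{2n})(z+\eta^n)$. As a function of $p$, this is proportional to $\sin\pi(p+\nu_n)\sin\pi(p+\nu_n')$, where $\nu_n$ and $\nu'_n$ are the fractional parts of $n\beta$ and $(n\beta+n+1)/2$. For irrational $\beta$ and $n\ne0$, put
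$$
G_n(p)=\frac{\Gamma(p+\nu_n)\Gamma(p+\nu_n')}{\Gamma(p+1-\nu_n)\Gamma(p+1-\nu'_n)} .
$$
Both $G_n$ and $G_{-n}=1/G_n$ are holomorphic, of polynomial growth, on $\operatorname{Re}p\ge0$.

The relation $\mathcal T_z[A^+]=\mathcal T_{1/z}[A^-]$ expresses the modes of $A^-$ as formal series in those of $A^+$. This *transition map* commutes with rescalings of $s$. By the reflection formula, its linear part is
$$
a_m^-/G_m(-p)=a_m^+/G_m(p),\qquad b_m^-G_m(-p)=b_m^+G_m(p). \tag{2.1}
$$

Fix $\beta$ with $q$ transcendental. Consider formal series $F^\pm_m(b;p)$ in $b_1,b_2,\dots$, defined for generic $p$. A coefficient of weight $k$ in $F_m^\pm$ is said to have *order* $m+k$.

**Definition 2.1.** The family $F^\pm$ is *admissible* if:

- **(A1)** the transition map sends the graph $a^+=F^+(b^+)$ onto the graph $a^-=F^-(b^-)$;
- **(A2)** each coefficient of $F^\pm$ extends meromorphically to $\pm\operatorname{Re}p>-\beta/2$, and is holomorphic of polynomial growth on $\pm\operatorname{Re}p\ge0$;
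- **(A3)** as $p\to+\infty$, one has $F_1^+(0;p)\sim Cp^{3\beta-2}$ with $C\neq0$, and each coefficient of $F^+$ of order $n\ge2$ is $o(p^{n(3\beta-2)})$.

**Theorem 2.2.** *Two admissible families coincide after a rescaling of $s$ independent of $p$.*

*Proof.* By (2.1) and (A2), the functions $F_1^\pm(0;p)/G_1(\pm p)$ glue to an entire function of polynomial growth. By (A3) it is a nonzero constant. Rescale $s$ so that this constant is the same for the two families.

Suppose that they still differ. Among the coefficients of $b_{m_1}\cdots b_{m_k}$ in $F_m^\pm$ where they differ, choose one of least order, then with largest $m$, then with least $k$. Let $\delta^\pm(p)$ be the differences.

A nonlinear term of the transition map sends a coefficient to coefficients that come later in this ordering. Indeed, additional factors $a$ raise the order. Additional factors $b$ lower $m$, raise $k$, or raise the order. So only (2.1) contributes, and
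$$
\delta^+(p)/G(p)=\delta^-(p)/G(-p),\qquad G=G_mG_{m_1}\cdots G_{m_k}.
$$
This is again a polynomial.

As $p\to+\infty$ we have $1/G_m=O(p^{m(2-3\beta)})$. For $m=1$ this is an equality of orders, and $G_2\to\infty$. For $m\ge3$ it follows from $1/G_m=O(p^2)$ and $\beta<\frac49$. By (A3) the polynomial tends to zero, so it vanishes. This is a contradiction. ∎

### 2.2. The ODE and its subdominant solution

For $n\in\{1,-1,-2,\dots\}$ write $\nu_n=n\beta+k_n$. Call $n$ *of type P* if $n+k_n$ is odd, and *of type U* otherwise. Let $u_1=1$, and let $u=(u_{-1},u_{-2},\dots)$ be formal parameters. Consider
$$
\mathcal D_\pm=\partial_x^3-U\partial_x-\tfrac12U'\pm P,\qquad
P=e^x+\sum_{\text{type P}}u_ns^ne^{\nu_nx},\qquad U=p^2+\sum_{\text{type U}}u_ns^ne^{\nu_nx}. \tag{2.2}
$$
The coefficients are generalized polynomials in $e^{x/3}$. The operators $\mathcal D_+$ and $-\mathcal D_-$ are adjoint, and the substitution $(x,s)\mapsto(x-i\pi,\eta s)$ exchanges $\mathcal D_+$ and $\mathcal D_-$.

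Let $(\beta,p)$ be generic. For $\lambda\in\{p,0,-p\}$, let $\phi_\lambda^\pm=e^{\lambda x}(1+\cdots)$ be the Frobenius solutions of $\mathcal D_\pm$. They are power series in $e^x$ and in the $u_ns^ne^{\nu_nx}$.

**Lemma 2.3.**

1. *There is a unique solution $\psi$ of $\mathcal D_+\psi=0$, formal in $u$, with the following behaviour as $\operatorname{Re}x\to+\infty$, $|\operatorname{Im}x|\le\pi$. At $u=0$, $\psi\sim e^{-x/3}\exp(-3e^{x/3})$. Each $u$-coefficient of $\log\psi$ has an asymptotic expansion in $x$ and in the monomials $s^ne^{(n\beta+l/3)x}$, $(n,l)\in\mathbb Z^2\setminus\{0\}$.*
2. *Put $Q(s;p)=\phi\psi''-\phi'\psi'+\phi''\psi-U\phi\psi$, with $\phi=\phi_p^-$, and $Q_0=Q|_{u=0}$. Each $u$-coefficient of $Q$ is a power of $s$ times an entire function of finite order. As $s\to\infty$ in $|\arg s|\le\pi-\varepsilon$,*
$$
Q_0(s)=(C+o(1))\,s^{-p/\beta}\exp\frac{\pi c\,s^\rho}{\sin\pi\rho},\qquad C\ne0, \tag{2.3}
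$$
*and each $u$-coefficient of $Q/Q_0$ is bounded by a power of $\log|s|$.*

*At $u=0$ these statements hold for all $(\beta,p)$, locally uniformly.*

*Proof.* Put $P_0=e^x+se^{\beta x}$. The function $r=\psi'/\psi$ satisfies
$$
r''+3rr'+r^3-Ur-\tfrac12U'+P=0 .
$$
This equation has a formal WKB solution starting with $-P_0^{1/3}$. Its linearization has characteristic roots $\sqrt3e^{\pm i\pi/6}P_0^{1/3}(1+o(1))$.

Take a path to $+\infty$ on which $|P_0|$ is large and $\operatorname{Re}(e^{\pm i\pi/6}P_0^{1/3}dx)\ge\varepsilon'|P_0^{1/3}dx|$. Variation of constants from infinity inverts the linearization with a gain $|P_0|^{-2/3}$, in any sup norm whose weight has bounded logarithmic derivative. As in [Le48, CGM23], a contraction gives an exact solution at $u=0$ with this WKB expansion. The $u$-coefficients then solve linear equations, to which the same estimate applies in turn. For fixed $s$, the paths $\operatorname{Im}e^{x/3}=\mathrm{const}$ give (1).

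For (2), let $x_0=y_0-\beta^{-1}\log|s|$ with $y_0$ large, and $x_*=(1-\beta)^{-1}\log|s|$. The real half-line $x\ge x_0$ is a path as above, uniformly in $|\arg s|\le\pi-\varepsilon$. The half-line $x\ge x_*+1$ is such a path for all $\arg s$, which gives the finite order. We have
$$
\int_{\mathbb R}(P_0^{1/3}-e^{x/3})\,dx=\frac{\pi cs^\rho}{\sin\pi\rho}.
$$
Divide $\psi$ by the exponential of this integral, and put $y=x+\beta^{-1}\log s$. The result tends to the subdominant solution of $\psi'''-p^2\psi'+e^{\beta y}\psi=0$. Also, $s^{p/\beta}\phi$ tends to a Frobenius solution of the adjoint equation. That solution has positive coefficients, so it is dominant. This proves (2.3).

For $n<0$ we have $n+k_n\le0$, so $|s^ne^{\nu_nx}|\le e^{(n+k_n)x_*}\le1$ for $x\le x_*$. Hence the $u$-coefficients of $r$ are bounded on $[x_0,x_*+1]$. For $x\ge x_*+1$, each of their WKB terms is a convergent series in powers of $e^{x-x_*}$, with uniformly bounded coefficients. The remainder after enough terms is uniformly integrable. Integrating, we find that the $u$-coefficients of $\log\psi(x_0)$ are $O(\log|s|)$. Those of $e^{-px_0}\phi(x_0)$ are bounded, and the same holds for derivatives. Evaluating $Q$ at $x_0$ completes the proof. ∎

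### 2.3. The admissible family of the ODE

**Proposition 2.4.** *Let $A^\pm(s)=Q(s;\pm p)$. Eliminating $u$ from their modes gives an admissible family $F^\pm$, and*
$$
-F_1^+(0;p)=\frac{\Gamma(\beta)\Gamma(1-\frac32\beta)}{2\Gamma(1-\frac12\beta)}\,G_1(p). \tag{2.4}
$$
*The $u$-coefficients of $\mathcal T_z[A^+]$ are holomorphic on $\mathbb C^*$. In particular,*
$$
zQ^{[-2]}Q^{[1]}+Q^{[2]}Q^{[-1]}\quad\text{is divisible by }Q. \tag{2.5}
$$

*Proof. The functional relation.* Let $\psi_k=\psi(x-i\pi k,\eta^ks)$. The Wronskian $W(\psi_{-1},\psi_1)$ solves $\mathcal D_+$ and is subdominant on the real axis. So $W(\psi_{k-1},\psi_{k+1})=C\psi_k$. The factor $C$ does not depend on $s$, because $s^ne^{(n\beta+l/3)x}$ is independent of $x$ only if $n=0$.

By Jacobi's identity, $W(\psi_{-2},\psi_0,\psi_2)=C^3$. Hence $\psi_{-2}-t\psi_0+\tilde t\psi_2-\psi_4=0$, where $t,\tilde t$ have coefficients holomorphic in $s\ne0$. Taking the Wronskian with $\psi_2$ gives
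$$
W(\psi_{-2},\psi_2)=C(t\psi_1-\psi_3).
$$
Let $\alpha_k$ and $\alpha_k'$ be the coefficients of $\phi_{-p}^\pm$ and $\phi_0^\pm$ in $\psi_k$. Then $\alpha_k=\mathrm{const}\cdot z^{-k/2}A^{+[k]}$. With $C'=C/p$,
$$
\alpha_{k-1}\alpha'_{k+1}-\alpha_{k+1}\alpha'_{k-1}=C'\alpha_k,\qquad
\alpha_{-2}\alpha'_2-\alpha_2\alpha'_{-2}=C'(t\alpha_1-\alpha_3).
$$
Eliminating $\alpha'$ gives $t=\mathcal T_z[A^+]$. Replacing $p$ by $-p$ gives $t=\mathcal T_{1/z}[A^-]$.

*A recursion for $Q$.* For a monomial $\mathsf u=\prod(u_ns^n)^{l_n}$ put $\nu(\mathsf u)=\sum l_n\nu_n$. Let $\Gamma_p(y)=\Gamma(y+1-p)\Gamma(y+1)\Gamma(y+1+p)$, and write
$$
\phi_p^-=\sum_{\mathsf u}\mathsf u\sum_{y\in p+\nu(\mathsf u)+\mathbb N}d_{\mathsf u}(y)\frac{\Gamma_p(p)}{\Gamma_p(y)}e^{yx}.
$$
Then $d_1=1$, and
$$
d_{\mathsf u}(y)-d_{\mathsf u}(y-1)=\sum_nw_n(y)\frac{\Gamma_p(y-1)}{\Gamma_p(y-\nu_n)}\,d_{\mathsf u/(u_ns^n)}(y-\nu_n). \tag{2.6}
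$$
Here $w_n=1$ for type P and $w_n=y-\nu_n/2$ for type U, and $d_{\mathsf u}$ vanishes below its range.

By the formulas of Stirling and Euler–Maclaurin, $d=\sum\mathsf u\,d_{\mathsf u}(y)$ has an expansion in powers of $y$ and $\log y$. It is the product of a $y$-independent series $\tilde Q$ and a formal solution of (2.6) whose part of degree $n$ in $s$ contains only exponents in $3n\beta+\mathbb Z$.

The sum for $\phi_p^-$ has a saddle point at $y\approx e^{x/3}$. It turns this formal solution into a dominant formal solution of $\mathcal D_-$, whose logarithm contains only constants and the terms listed in Lemma 2.3(1). The pairing of the latter with $\psi$ is independent of $s$. Thus $Q$ and $\tilde Q$ have the same modes: they are read from the constant term of the expansion of $\log d$.

*First order.* For $\mathsf u=u_ns^n$, the sum (2.6) is Dougall's very well poised ${}_5F_4(1)$ with parameters $(2p+\nu_n;\,p+\nu_n,\,\nu_n,\,p+\nu_n')$. Its constant term, obtained by continuation in $\nu_n$, is
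$$
\frac{\Gamma(\nu_n)\Gamma(1-\nu_n-\nu'_n)}{2\Gamma(1-\nu_n')}\,G_n(p).
$$
This gives (2.4). It also shows that $u\mapsto b^+$ is a triangular change of variables whose diagonal entries are invertible on $\operatorname{Re}p\ge0$. So $F^\pm$ are defined, and (A1) holds.

*Property (A2).* All terms of (2.6) are meromorphic in $p$. For $\operatorname{Re}p\ge0$, the arguments of the Gamma functions have positive real part. The coefficients and remainders in Stirling's expansion are then holomorphic and polynomially bounded in $p$. These properties pass to products and partial sums, hence to the modes, hence to $F^+$. Finally, $F^-(b;p)=F^+(b;-p)$.

*Property (A3).* Put $y=p\xi$, and hold the quantities $\tilde u_n=G_n(p)u_ns^n$ fixed as $p\to+\infty$. The sums (2.6) become Riemann sums, with integrable singularities $(\xi-1)^{\nu_n-1}$. By induction on $\mathsf u$,
$$
d\longrightarrow\exp\sum_n\tilde u_n\int_1^\xi \xi^{\,\epsilon_n}(\xi^3-\xi)^{\nu_n-1}d\xi ,
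$$
with $\epsilon_n=0$ for type P and $\epsilon_n=1$ for type U. The Stirling and Euler–Maclaurin remainders are uniform for $\xi\ge2$, so the expansions at $\xi=\infty$ converge too. Logarithms affect only the $s$-independent factor. Thus the modes become linear in $\tilde u$ in the limit. Since $G_1\sim p^{3\beta-2}$, this is (A3). ∎

### 2.4. Zeros at $u=0$

**Proposition 2.5.** *For all $(\beta,p)$ we have $Q_0(s)=Q_0(0)\prod_{j\in\mathbb J}(1+s/s_j)$, where $(s_j)$ solves the first line of (1.2) with $g=0$.*

*Proof.* By (2.6), the Taylor coefficients of $Q_0/Q_0(0)$ are positive. So $Q_0$ has order $\rho<1$ by (2.3), and it is a product as stated, with $\arg s_j\to0$. Relation (2.5) holds at $u=0$ for all parameters, by continuity.

Suppose that $\operatorname{Re}s_j>0$ for all $j$. If some $s_j$ is not real, let $s_*$ have the largest argument. Then $x=s_*/s_k$ has $\operatorname{Im}x\ge0$, strictly for large $k$. Therefore
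$$
|(1-q^{-2}x)(1+qx)|\le|(1-q^2x)(1+q^{-1}x)|\ne0,
$$
strictly for large $k$. This contradicts (2.5) at $s=-s_*$. Hence the set of parameters for which all $s_j$ are positive is open, as well as closed.

This set is not empty. For generic $p>0$ and $Q_0(s)=0$, the solution $\psi$ tends to a constant at $-\infty$. The real part of $\int\bar\psi\,\mathcal D_+\psi=0$ reads
$$
\tfrac12p^2|\psi(-\infty)|^2+\int\operatorname{Re}P_0\,|\psi|^2=0,
$$
so $\operatorname{Re}s<0$.

Let $N(t)=\sum_k\vartheta(t/s_k)$. At $s=-t$, the expression (2.5) is a nonvanishing multiple of $\cos(N(t)-\pi p)$, and $N'>0$. So the zeros are simple, and $N(s_j)=\pi(I_j+p)$, where $I_j-j$ is a nondecreasing sequence of nonnegative integers. From (2.3) we get $cs_j^\rho=I_j+p/\beta+o(1)$. If $I_j-j\ge1$ for large $j$, the product is smaller than (2.3) on $\mathbb R_+$ by a factor $s^{-1+o(1)}$. Hence $I_j=j$. ∎

## 3. The Bethe equations

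### 3.1. Existence, uniqueness and analyticity

The kernel $K(\theta)=\frac d{d\theta}\vartheta(e^{\theta/\rho})$ is even, positive and $O(e^{-|\theta|/\rho})$. Its Laplace transform is
$$
\hat K(a)=\int K(\theta)e^{a\theta}d\theta=\pi-\pi\,\frac{(2\cos\frac{\pi a}3-1)\sin\pi\rho\beta a}{\sin\pi\rho a},\qquad|a|<1/\rho .
$$
In particular $\hat K(0)=\pi(1-\beta)$ and $\hat K(1)=\pi$.

**Proposition 3.1.** *For $g\ge0$, the system (1.2) has a unique solution. The function $B$ is real analytic on $[0,\infty[$, and its Taylor coefficients at $0$ are continuous in $(\beta,p)$. Moreover,*
$$
B(g)\sim\frac{\pi^2c^2\sin\pi\rho\beta}{\sqrt3\,\sin\pi\rho}\,g^\rho,\qquad g\to\infty. \tag{3.1}
$$

*Proof. Uniqueness.* For $g>0$ put $s_j=\sqrt g\,e^{\theta_j/\rho}$ and $\bar s_j=\sqrt g\,e^{-\theta_{-j}/\rho}$. Let
$$
n(\theta)=\#\{k>0:\theta_k<\theta\}-\#\{k<0:\theta_k>\theta\}.
$$
The equations become $(K*n)(\theta_j)=\pi(j+p)$, for $j\in\mathbb Z+\frac12$. The left side is strictly increasing in each difference $\theta_j-\theta_k$. The difference of two solutions tends to zero, and cannot have a positive maximum. This gives uniqueness. The same argument applies to each half when $g=0$.

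*Existence.* For $g=0$ use Proposition 2.5. For $g>0$ define $\theta(y)$ by $2cg^{\rho/2}\sinh\theta(y)=y$. Since $K*\sinh=\pi\sinh$, the sequences $\theta_j=\theta(j\pm2)$ satisfy
$$
\big|(K*n)(\theta_j)-\pi(j\pm2\beta)\big|\le\tfrac\pi2(1-\beta).
$$
So they are a supersolution and a subsolution. Given a sequence, solve the equations for $\theta_j$ with $n$ frozen. This map preserves the order, and monotone iteration gives a solution with $\theta(j-2)\le\theta_j\le\theta(j+2)$.

These bounds also give
$$
B(g)\sim4c^2g^\rho\iint_{\mathbb R_+^2}\vartheta(e^{-(\theta+\theta')/\rho})\cosh\theta\cosh\theta'\,d\theta\,d\theta'=c^2g^\rho\hat K'(1),
$$
which is (3.1).

*Analyticity.* Fix a solution at $g_0\ge0$, and replace $s_j,\bar s_j$ by $s_je^{x_j},\bar s_je^{-x_{-j}}$. Let $X$ be the space with norm $\sup|j|^{3/2}|x_j|$. Divide the $j$-th equation by the sum of its kernel entries, which is asymptotic to $\pi\rho|j|$. We obtain a holomorphic map $X\times\mathbb C\to X$ near $(0,g_0)$.

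Its differential in $x$ is $1-\mathsf P$, where $\mathsf P$ is a stochastic matrix whose entries are positive within each half. Riemann sums give
$$
|j|^{3/2}\sum_k\mathsf P_{jk}|k|^{-3/2}\longrightarrow\hat K(\tfrac12)/\hat K(1)<1 .
$$
Hence $\mathsf P$ is a contraction plus an operator of finite rank. By the maximum principle $1-\mathsf P$ is injective, so it is invertible. The implicit function theorem applies.

At $g_0=0$ the roots are continuous in $(\beta,p)$, with locally uniform asymptotics. The inverse is then locally uniformly bounded, since a sequence of approximate null vectors would converge to a null vector. So $B$ is holomorphic and bounded on a fixed disc, locally in $(\beta,p)$. For fixed $g>0$ it is continuous in $(\beta,p)$, by the barriers and uniqueness. Vitali's theorem gives the continuity of the Taylor coefficients. ∎

### 3.2. Comparison with the ODE

**Proposition 3.2.** *Let $(\beta,p)$ be generic, and let $F=F^+$ be as in Proposition 2.4. The modes of $A_B(s)=\prod_j(1+s/s_j)(1+g/(s\bar s_j))$ are the unique solution in $\mathbb C[[g]]$ of*
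$$
a_m=F_m(b;p),\qquad b_m=g^mF_m\big((g^ka_k)_k;-p\big). \tag{3.2}
$$

*Proof.* Uniqueness is clear by iteration. By the symmetry $s\mapsto g/s$, it suffices to prove the first equation.

Choose $u=u(g)$ so that $Q$ and $A_B$ have the same modes $b$. Remove the common factor $\exp(-\sum b_ms^{-m}/m)$, and normalize both functions to be $1$ at $s=0$. Let $\delta(s)$ be their difference at the first order in $g$ where they might differ. It is entire of finite order, and $\delta(0)=0$. By Lemma 2.3, and because $X\subset\ell^1$, the function $f=\delta/Q_0$ is bounded by a power of $\log|s|$ in each sector $|\arg s|\le\pi-\varepsilon$.

Let $s_j$ now denote the roots at $g=0$, and let $x_j$ be the value of $\delta/(sQ_0')$ at $-s_j$. Both $Q$ and $A_B$ satisfy (2.5) near $-s_j$. With $k(x)=x\vartheta'(x)$, subtraction gives
$$
2i\,x_j\sum_lk(s_j/s_l)=\big(f^{[-2]}+f^{[1]}-f^{[2]}-f^{[-1]}\big)(-s_j). \tag{3.3}
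$$
The sum on the left grows like $j$, so $x_j\to0$.

The function $f-\sum_lx_ls/(s+s_l)$ is entire of finite order. It is $O(|s|^\rho)$ outside arbitrarily narrow sectors, and it vanishes at $0$. By the Phragmén–Lindelöf theorem it is zero. Now (3.3) reads $\sum_lk(s_j/s_l)(x_j-x_l)=0$. The maximum principle gives $x=0$, and hence $\delta=0$. ∎

## 4. Universal identities for transfer matrices

In this section $(\beta,p)$ is generic. Put $d_m=\eta^m+\eta^{-m}-1$ and $\kappa_m=(\eta^m-\eta^{-m})d_m$.

### 4.1. Preliminaries on $A_2^{(2)}$

Consider words in two letters $e\in\{1,-2\}$, called charges. Let $(\mathbf w,\mathbf w')$ be the sum, over the permutations taking $\mathbf w$ to $\mathbf w'$, of the product of $q^{-ee'}$ over the inversions. The quotient $\mathfrak f$ of the free algebra by the radical of this form is the nilpotent part of $U_v(A_2^{(2)})$, with $v^2=q^{-1}$ [Lu93].

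Let $\Theta$ be the canonical element of the form. We normalize the raising generators so that the universal $R$-matrix at level zero is $R=\Theta\,q^{j\otimes j}$, where $j$ is the weight. The letter $e$ lowers the weight by $e$ in the first factor, and raises it by $e$ in the second.

Let $V(\xi)$ be the evaluation module with weights $1,0,-1$. Its raising and lowering generators are proportional to $\xi^{1/3}$ and $\xi^{-1/3}$. A *chain* is a tensor product of such modules. We use the following known facts.

**(R1)** [IK81, KT92, BGKNR11] On $V(\xi)\otimes V(\xi')$,
$$
R=q\exp\Big(\sum_m\frac{\kappa_m(\xi'/\xi)^m}{m\,d_m^2}\Big)\bar R .
$$
The Izergin–Korepin matrix $\bar R$ satisfies $\bar R_{12}\bar R_{21}=1$, and it is the flip when $\xi=\xi'$. On $V(s/\eta)\otimes V(\xi)$, with the second factor in its top state and $x=s/\xi$, its diagonal entries are
$$
1,\qquad q\frac{1-x/\eta}{1-\eta x},\qquad q^2\frac{(1-x/\eta)(1-x)}{(1-\eta x)(1-\eta^2x)} .
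$$
For the bottom state this list is reversed.

**(R2)** For a chain with sites $\xi_1,\dots,\xi_N$, the transfer matrices $\bar T(s)=\operatorname{Tr}_{V(s/\eta)}(\zeta^j\bar R)$ commute. Let $D(s)=\prod(1-s/\xi_i)$. Then $\tau=q^{-N}D^{[1]}D^{[2]}\bar T$ is a polynomial of degree $2N$. Writing $f\langle k\rangle=f(\eta^k\xi_i)$, one has the fusion identities
$$
\tau\langle1\rangle\tau\langle-2\rangle=D\langle2\rangle D\langle3\rangle D\langle-2\rangle D\langle-3\rangle,\qquad
\tau\langle1\rangle\tau\langle-1\rangle=D\langle3\rangle D\langle-2\rangle\tau\langle0\rangle .
$$
See [HCLYSW14]. The twist $\zeta^j$ does not affect their proof, and the scalar factors can be read on the top vector.

**(R3)** [KT92, Da00] One of the two extreme diagonal entries of $\Theta$ on $V(s/\eta)\otimes\mathfrak f$ is $\exp\sum c_mh_ms^{-m}$, with $c_m\ne0$. Here the $h_m$ are the imaginary root vectors. At $q=1$ they specialize to those of the classical nilpotent algebra $\mathfrak n$.

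Chains separate the elements of $\mathfrak f$, even on a subspace of prescribed weight. Indeed, consider the matrix elements in which each of $N$ sites receives exactly one letter. Up to nonzero constants, they are the pairings with the words of length $N$. Further sites, receiving no letter, adjust the weight.

### 4.2. The spectrum of a chain

**Lemma 4.1.** *Let the sites and the twist be generic. Then $\bar T$ has simple spectrum on the subspace of weight $w$. For each eigenvalue, and each choice $y=(\zeta q^{-w})^{\pm1}$, there is a polynomial $\mathsf Q$ with $\mathsf Q(0)=1$ and*
$$
\tau=yD^{[1]}D^{[2]}\frac{\mathsf Q^{[-2]}}{\mathsf Q}+D^{[-1]}D^{[2]}\frac{\mathsf Q^{[2]}\mathsf Q^{[-1]}}{\mathsf Q\,\mathsf Q^{[1]}}+y^{-1}D^{[-1]}D\frac{\mathsf Q^{[3]}}{\mathsf Q^{[1]}} . \tag{4.1}
$$
*At each root of $\mathsf Q$,*
$$
yD^{[1]}\mathsf Q^{[-2]}\mathsf Q^{[1]}=-D^{[-1]}\mathsf Q^{[2]}\mathsf Q^{[-1]}\neq0 . \tag{4.2}
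$$
*If the sites form groups of different orders of magnitude, so do the roots. A group of $N'$ sites with limiting weight $w'$ carries $N'\mp w'$ roots.*

*Proof.* The statement is algebraic, so after an automorphism of $\mathbb C$ we may assume $|\eta|<1$. Equation (4.1) has a unique solution in $1+s\mathbb C[[s]]$. By substitution, it satisfies
$$
y^3D^{[-1]}DD^{[1]}\mathsf Q^{[-4]}=y^2D^{[1]}\tau^{[-2]}\mathsf Q^{[-2]}-yD^{[-3]}\tau^{[-1]}\mathsf Q+D^{[-1]}D^{[-2]}D^{[-3]}\mathsf Q^{[2]} .
$$
So $\mathsf Q$ converges and continues meromorphically. Poles can arise only from the points $s=\eta\xi_i,\ \xi_i,\ \xi_i/\eta$.

At $s=\eta^3\xi_i$ the equation reads $yD\langle2\rangle D\langle3\rangle\mathsf Q\langle-1\rangle=\tau\langle1\rangle\mathsf Q\langle1\rangle$. Together with (R2), this makes the right side vanish at $s=\eta^{\pm1}\xi_i$. Again by (R2), the right side at $s=\xi_i$ is a multiple of the equation at $s=\eta^2\xi_i$. Thus $\mathsf Q$ is entire. All coefficients of the equation have degree $3N$, so $\mathsf Q$ has polynomial growth and is a polynomial.

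Now separate the scales. At an intermediate scale, $\tau$ reduces to a monomial times $y'+1+1/y'$, where $y'=yq^{\pm2w''}$ and $w''$ is the total weight of the smaller sites. Let $N''$ be the number of these sites. In the reduction of (4.1), both extreme exponents $n$ of $\mathsf Q$ must satisfy $yq^{2N''-2n}=y'$. This gives the distribution of the roots.

If all sites are separated, the numbers $y'$ distinguish the eigenvalues. At the scale of one site, $\mathsf Q$ reduces to a one-site polynomial. By (R1) and (4.1), these are $1$,
$$
1-\frac{1+\eta y}{y+\eta}x,\qquad
1-\frac{\eta(1+\eta)(y^2-1)}{(y-\eta^2)(y+\eta)}x+\frac{\eta^3(y-1)^2(y+1)}{(y-\eta^2)^2(y+\eta^2)}x^2 .
$$
Their roots, and the ratio of the last two, are nonconstant functions of $y$. So the factors in (4.2) are generically nonzero, and (4.2) expresses the absence of poles in (4.1). ∎

### 4.3. The evolution operator

Let spaces 1 and 3 be $\mathfrak f$-modules, with $\mathfrak f$ acting by lowering and by raising operators respectively. Let space 2 be $V(s/\eta)$. The *sector* $j$ is the subspace where $j_1=-j$ and $j_3=j$. Define
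$$
T(s)=\operatorname{Tr}_2\big(z^{j_2}R_{12}^{-1}R_{23}\big)=\sum_{m\in\mathbb Z}T_ms^m,\qquad \mathsf K=R_{13}z^{j_1}.
$$
On each sector these are elements of $\mathfrak f\otimes\mathfrak f$, completed by the length of words. When spaces 1 and 3 are chains, we may measure their weights from any origins $w_1,w_3$. Then $T$ is a scalar multiple of $\bar T$, with $\zeta=zq^{w_1-w_3}$.

Since chains separate $\mathfrak f$, the operators $T_m$ and $\mathsf K$ commute. The leading term of $T_0$ on the sector $j$ is $zq^{2j}+1+z^{-1}q^{-2j}$. Let $\Pi$ be the formal spectral projector of $T_0$ that deforms the projector on the sector $0$.

**Theorem 4.2.** *On the range of $\Pi$ there are unique modes $a_m^\pm,b_m^\pm$, formal series in the $T_n$, such that $T=\mathcal T_{z^{\pm1}}[A^\pm]$. For either sign,*
$$
\mathsf K=\exp\sum_{m\ge1}\frac{\kappa_m}m\,a_m^\pm b_m^\pm . \tag{4.3}
$$
*Suppose that space 3 is a chain, with origin at its highest weight for the sign $+$, or at its lowest weight for the sign $-$. Let $\mathsf K_i$ be $T(\eta\xi_i)$ with $R_{23}$ replaced by $\bar R_{23}$. Then*
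$$
b_m^\pm=-\frac1{d_m}\sum_i\xi_i^m,\qquad \mathsf K_i=\mathrm{const}\cdot\exp\sum_m\frac{\kappa_m}{m\,d_m}a_m^\pm\xi_i^m . \tag{4.4}
$$

*Proof.* The nonconstant coefficients of $T=\mathcal T_{z^{\pm1}}[A^\pm]$ determine the modes. The remaining assertions are identities in $\mathfrak f\otimes\mathfrak f$, or in $\mathfrak f$ for (4.4). So it suffices to check them on eigenvectors for two chains, the second having small sites.

Let $\xi_i,\lambda_l$ be the sites and roots of the first group, and $\xi'_i,\lambda'_l$ those of the second. By (R1) and Lemma 4.1, the eigenvalue of $T$ is $\mathcal T_{z^{\pm1}}[A]$, with
$$
a_m=\sum\lambda_l^{-m}-\frac1{d_m}\sum\xi_i^{-m},\qquad b_m=\sum\lambda_l'^{\,m}-\frac1{d_m}\sum\xi_i'^{\,m}.
$$
At any site $\xi$, formula (4.1) gives $\bar T(\eta\xi)=\zeta^{\pm1}q^{\deg\mathsf Q}\,\mathsf Q(\xi/\eta)/\mathsf Q(\eta\xi)$. For an extreme weight there are no roots $\lambda'$, and (4.4) follows.

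For (4.3), take a first chain with $N$ sites and origin $0$. It carries $N$ roots. Since $\bar R$ is the flip at equal arguments, $\prod_i\bar T(\eta\xi_i)=\bar R_{13}\zeta^{j_1}$. Restoring the scalar factors in (R1), we get
$$
\mathsf K=\Big[z^{\pm N}q^{N^2}\prod_{i,l}\frac{1-\xi_i/(\eta\lambda_l)}{1-\eta\xi_i/\lambda_l}\Big]\exp\Big(-\sum_m\frac{\kappa_mb_m}{m\,d_m}\sum_i\xi_i^{-m}\Big).
$$
Multiply the equations (4.2) over the roots $\lambda_l$. The factors
$$
\frac{(1-\eta^{-2}x)(1-\eta x)}{(1-\eta^2x)(1-\eta^{-1}x)},\qquad x=\lambda_l/\lambda_{l'},
$$
have product $\eta^{-N^2}$. Using $\eta^{N^2}=(-1)^Nq^{N^2}$, we find that the bracket equals $\exp\sum_m(\kappa_mb_m/m)\sum_l\lambda_l^{-m}$. This proves (4.3). ∎

Let $\mathfrak f^0=\bigoplus_n\mathfrak f^0_n$ be the neutral part of $\mathfrak f$, where $\mathfrak f_n^0$ is spanned by words of length $3n$. Let $b_m^\circ\in\mathfrak f_m^0$ be the leading term of $b_m^\pm$, obtained by taking space 1 trivial.

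**Lemma 4.3.** *The $b_m^\circ$ are algebraically independent, and they generate their own centralizer in $\mathfrak f^0$.*

*Proof.* Independence follows from (4.4). It remains to bound the dimension of the centralizer in $\mathfrak f_n^0$ by the number of partitions of $n$.

This dimension can only increase under specialization. Let $z$ tend to $0$ or $\infty$, and then let $q\to1$. By (R3), it suffices to bound the centralizer of $h_2$ in $U(\mathfrak n)\cong\operatorname{Sym}\mathfrak n$.

Realize $\mathfrak n$ in the twisted loop algebra of $\mathfrak{sl}_3$, so that $h_2=\operatorname{diag}(1,0,-1)t^2$. On products of $k\ge1$ real root vectors, $\operatorname{ad}h_2$ acts as multiplication by $\sum_{i\le k}j_it_i^2$ with all $j_i\ne0$. This is injective. So the centralizer is $\mathbb C[h_1,h_2,\dots]$. ∎

## 5. The massive ODE/IM correspondence

### 5.1. Vertex operators and perturbation theory

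Let $\mathcal F=\bigoplus_{j\in\mathbb Z}\mathcal F_j$ be a sum of Fock spaces for $[\alpha_m,\alpha_n]=m\delta_{m+n,0}$, with vacuum $|0\rangle\in\mathcal F_0$. Put
$$
L=\tfrac12\beta j^2-pj+\sum_{n>0}\alpha_{-n}\alpha_n .
$$
Since $|p|<\beta/2$, the vacuum is a simple isolated ground state. Let $V_e$ shift $j$ by $e$ and act as $:\!\exp(e\sqrt\beta\sum_{n\ne0}\alpha_{-n}/n)\!:$, and set $V_e(u)=e^{iuL}V_ee^{-iuL}$. For a neutral word,
$$
\langle0|V_{e_1}(u_1)\cdots V_{e_n}(u_n)|0\rangle=e^{-ip\sum e_iu_i}\prod_{i<k}\Big(2i\sin\frac{u_i-u_k-i0}2\Big)^{\beta e_ie_k}. \tag{5.1}
$$
Consequently,
$$
V_e(u)V_{e'}(u')=q^{ee'}V_{e'}(u')V_e(u)\qquad\text{for }0<u-u'<2\pi. \tag{5.2}
$$

Consider a cluster of $n_1$ charges $1$ and $n_2$ charges $-2$, with $n_1+n_2\ge2$ and total charge $J$. Its degree in (5.1) is $\frac\beta2(J^2-n_1-4n_2)$. This exceeds $1-n_1-n_2$, because $\beta<\frac12$ and $3n_1+J^2\ge4$. By power counting, (5.1) is locally in $L^r$ for some $r>1$.

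We regularize $V_e$ by the bounded operator $e^{-\delta L}V_ee^{-\delta L}$. The logarithm of the modulus of a regularized correlator is a Poisson average of translates of the unregularized one. By Jensen's inequality, the $L^r$ bound is uniform in $\delta$. So correlators converge locally in $L^1$ as $\delta\to0$.

Let $\mathbb D$ be the span of the symbols $\int f(u)V_{e_1}(u_1)\cdots V_{e_n}(u_n)|0\rangle\,du$, with $f$ bounded and rapidly decreasing. We divide by the symbols that pair to zero with all covectors of the same form. Define $\mathbb D_2$ in the same way for two copies of $\mathcal F$. Smeared products of vertex operators act on these spaces. No Hilbert norm is used.

We consider two formal Hamiltonians $\mathsf H=\mathsf H_0+W$. The *light-front* Hamiltonian is
$$
L+i\sum_eV_e(0)\otimes y_e,
$$
where the $y_e$ are the generators of $\mathfrak f$. The *bulk* Hamiltonian, on $\bigoplus_j\mathcal F_j\otimes\mathcal F_j$, is
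$$
L\otimes1+1\otimes L-\sum_e\mu_e\int_0^{2\pi}V_e(x)\otimes V_e(-x)\,dx . \tag{5.3}
$$
Let $P_0$ be the ground state projector of $\mathsf H_0$, and let $S$ be the inverse of $\mathsf H_0$ on the complement.

**Lemma 5.1.** *The Dyson and Rayleigh–Schrödinger series for these Hamiltonians are defined on $\mathbb D$ and $\mathbb D_2$, and they satisfy the identities valid for bounded perturbations. The moments $\langle0|WS^{k_1}W\cdots S^{k_n}W|0\rangle$ are continuous in $(\beta,p)$. They equal the absolutely convergent Euclidean integrals obtained from*
$$
S^k=\int_0^\infty\frac{\tau^{k-1}}{(k-1)!}\,(e^{-\tau\mathsf H_0}-P_0)\,d\tau .
$$

*Proof.* Because of the gap, $P_0$ and $S^k$ have the form $\int f(t)e^{it\mathsf H_0}dt$, with $f$ bounded and rapidly decreasing. So all matrix elements in the series are integrals of correlators against such densities. They converge as $\delta\to0$, and they are continuous in the parameters.

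The Euclidean integrands are locally integrable by the same power counting. They decay exponentially in each time gap, once $P_0$ has been subtracted. The regularization only translates the gaps, so these integrals converge as well. ∎

### 5.2. Light-front evolution

Let $(\beta,p)$ be generic. For an interval $I$ of length at most $2\pi$, put $x_e^I=\int_IV_e(u)du$. By (5.2), a word $\mathbf w$ in the $x_e^I$ equals $\sum_{\mathbf w'}(\mathbf w,\mathbf w')J_I(\mathbf w')$, where $J_I$ denotes the ordered integral. Hence the $x^I_e$ represent $\mathfrak f$, and
$$
\mathcal L_I:=\operatorname{Pexp}\int_I\sum_eV_e(u)\otimes y_e\,du=\Theta(x^I,y).
$$
Take $\mathcal F$ as space 1, with $I=[0,2\pi]$ and $j_1=-j$. Since $e^{-2\pi iL}=q^{-j^2}z^{-j}$, we have $\mathsf K=\mathsf U(2\pi)$, where
$$
\mathsf U(a)=\mathcal L_{[2\pi-a,2\pi]}\,e^{-iaL},\qquad0\le a\le2\pi .
$$
This is the group $e^{-ia\mathsf H}$ of the light-front Hamiltonian, conjugated by $e^{2\pi iL}$.

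**Lemma 5.2.** *$T(s)$ commutes with $\mathsf U(a)$. The same holds when $\mathcal F$ is space 3, with $j_3=j$.*

*Proof.* Let $X=\mathcal L_{[0,2\pi-a]}$, $Y=\mathcal L_{[2\pi-a,2\pi]}$ and $C_{ik}=q^{j_ij_k}$. Then $R_{12}=(Y_{12}C_{12})\hat X$, where $\hat X=C_{12}^{-1}X_{12}C_{12}$ commutes with $Y_{13}$ by (5.2). The Yang–Baxter equation for $Y_{12}C_{12}$, $Y_{13}C_{13}$, $R_{23}$ gives
$$
Y_{13}^{-1}TY_{13}=\operatorname{Tr}_2\big(z^{j_2}\hat X^{-1}C_{13}R_{23}C_{12}^{-1}Y_{12}^{-1}\big)C_{13}^{-1}.
$$
Translating the interval gives
$$
e^{-iaL}Te^{iaL}=\operatorname{Tr}_2\big(z^{j_2}C_{12}^{-1}e^{-2\pi iL}Y_{12}^{-1}e^{2\pi iL}X_{12}^{-1}R_{23}\big).
$$
Use (5.2), and index matrix elements by the weights of space 2. On the sector $j$, both expressions equal
$$
\sum_{k,l,m}z^kq^{(2j+l-m)k}(X^{-1})_{km}(Y^{-1})_{lk}\otimes\Theta_{ml}.
$$
For space 3, the same computation starts from $R_{23}=(Y_{23}C_{23})(C_{23}^{-1}X_{23}C_{23})$. ∎

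Let $\Pi_0$ be the formal ground state projector of the group $\mathsf U$. It is an average of the $\mathsf U(a)$, so it commutes with $T$. Its leading term is $P_0\otimes1$, hence $\Pi\Pi_0=\Pi_0$.

**Proposition 5.3.** *There is an admissible family $F^\pm$ such that $a^\pm_m=F_m^\pm(b^\pm;p)$ on the range of $\Pi_0$, whatever space 3 is.*

*Proof. The graph.* Take $\mathfrak f$ itself as space 3. The range of $\Pi_0$ is a free right module of rank one over the completion of $\mathfrak f^0$. So the modes act as commuting elements of this completion, and $b_m$ has leading term $b_m^\circ$.

Apply Lemma 4.3 to the leading term of $a_m$, subtract the corresponding polynomial in $b$, and repeat. This gives $a_m^\pm=F^\pm_m(b^\pm)$. The identity then holds for every space 3. Both graphs describe the same $T$, so (A1) holds.

*A generating function.* Take for space 3 a chain as in (4.4). Then $\Pi_0$ has rank one. Let $k_i$ be the eigenvalue of $\mathsf K_i$.

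The $\mathsf K_i$ are the operators of the quantum Knizhnik–Zamolodchikov system at step zero. Their compatibility at any step follows from the Yang–Baxter equation [FR92]. Differentiate the compatibility relation in the step, and take the trace against $\Pi_0$. This gives $\xi_l\partial_{\xi_l}\log k_i=\xi_i\partial_{\xi_i}\log k_l$.

By (4.4), there is therefore a series $Z^\pm(b)=\sum_{n\ge1}Z_n^\pm$, with $Z_n^\pm$ of weight $n$, such that $\kappa_mF_m^\pm/m^2=\partial Z^\pm/\partial b_m$. Let $E$ be the ground state eigenvalue of the light-front Hamiltonian. By (4.3),
$$
-2\pi iE=\sum_nnZ_n^\pm .
$$
Power sums are algebraically independent for long chains. So it suffices to prove the properties in (A2) and (A3) for the term $E_n$ of $E$ with $3n$ vertex operators.

*Property (A2).* The term $E_n$ is a polynomial in the moments of Lemma 5.1. Their Euclidean integrands are built from
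$$
\prod_{i<k}\Big(2\sinh\frac{|\tau_i-\tau_k|}2\Big)^{\beta e_ie_k}\exp\Big(p\int j(\tau)d\tau\Big),
$$
where $j(\tau)$ is the sector at time $\tau$. Starting from the highest weight of the chain, only sectors $j\le0$ occur. Starting from the lowest weight, only $j\ge0$ occur. Hence the moments are holomorphic for $\pm\operatorname{Re}p>-\beta/2$, and bounded for $\pm\operatorname{Re}p\ge0$.

*Property (A3).* Consider a moment with $3l$ vertices, and let $p\to+\infty$. Cut the configuration at those gaps with $j=0$ that are longer than $1/p$, and rescale each piece by $p$. The interaction of two pieces is
$$
\exp\Big(\beta\iint\frac{j(\tau)j(\tau')\,d\tau\,d\tau'}{4\sinh^2\frac{\tau-\tau'}2}\Big).
$$
It is polynomially bounded in their rescaled lengths, and tends to $1$ at a fixed distance. So the configurations with $l'$ pieces contribute $O(p^{l'-3l+3l\beta})$, and $l'\le l$. For $l'=l\ge2$, the subtraction of $P_0$ cancels the leading term, by dominated convergence.

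Thus a moment is $o(p^{l(3\beta-2)})$, unless $l=1$ and $k_1=k_2=1$. Every product of several moments in $E_n$ contains some $k_i\ge2$. Hence $E_n=o(p^{n(3\beta-2)})$ for $n\ge2$. Finally, $E_1$ comes from a single word and has a positive integrand, so $E_1\sim Cp^{3\beta-2}$ with $C\ne0$. ∎

### 5.3. The ground state energy

**Theorem 5.4.** *For all $(\beta,p)$, the Rayleigh–Schrödinger series $E$ of the ground state of (5.3) is the Taylor series of $-\frac2\pi B(g)$. Here $g=C\mu_1^2\mu_{-2}$, with a constant $C=C(\beta,p)$.*

*Proof.* First let $(\beta,p)$ be generic. Let $\Phi$ be the formal ground state, and put $\Phi(t)=e^{it(\mathsf H_0-E)}\Phi$. With $u=t+x$ and $v=t-x$, the interaction density is $\sum_e\mu_eV_e(u)\otimes V_e(v)$. By (5.2), it commutes with itself at spacelike separation. Let $\mathcal S(\Omega)$ be its time-ordered exponential over a region $\Omega$ of the cylinder.

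Let $\Omega$ be the causal past of the point $(u,v)=(0,2\pi)$. The vector $\Psi_0=\mathcal S(\Omega\cap\{t>t_0\})\Phi(t_0)$ is independent of $t_0\ll0$. Translating $\Omega$ by $a$ in the direction $u$ adds the rectangle $[0,a]\times[0,2\pi]$. In this rectangle, time ordering may be replaced by ordering in $u$. By causal factorization and translation covariance,
$$
\mathcal L_{[0,a]}\Psi_0=e^{ia(L\otimes1-E/2)}\Psi_0,\qquad y_e=\tfrac i2\mu_e\,x_e^{[0,2\pi]} .
$$
So $\Psi=e^{2\pi iL\otimes1}\Psi_0$ satisfies $\mathsf U(a)\Psi=e^{-iaE/2}\Psi$. The same holds with the two factors exchanged.

Therefore $\Psi$ lies in the ranges of both ground state projectors. Their intersection has rank one, since the leading term of any vector in it is a multiple of $|0\rangle\otimes|0\rangle$. By Lemma 5.2, $\Psi$ is an eigenvector of $T(s)$. Let $a_m,b_m$ be the eigenvalues of $a_m^+,b_m^+$.

By Propositions 5.3 and 2.4 and Theorem 2.2, the first equation of (3.2) holds after a rescaling of $s$. The proof of Proposition 5.3 applies equally with $\mathcal F$ as space 3 and the chain as space 1. The substitution $s\mapsto1/s$ exchanges $a$ and $b$, and turns $\mathcal T_z$ into a shift of $\mathcal T_{1/z}$. The couplings multiply $\mathfrak f_n^0$ by a constant times $\mu_1^2\mu_{-2}$, raised to the power $n$. So the second equation of (3.2) holds, with $g=C\mu_1^2\mu_{-2}$.

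By Proposition 3.2, $a_m=\sum_j(-1/s_j)^m$ and $b_m=\sum_k(-g/\bar s_k)^m$. Since $\sum_m\kappa_mx^m/m=2i\vartheta(x)$, formula (4.3) becomes
$$
e^{-i\pi E}=e^{2iB(g)} .
$$
This proves the theorem for generic parameters.

The constant $C$ is the ratio of the first coefficients of the two series, and $B'(0)>0$. So $C$ extends continuously. Lemma 5.1 and Proposition 3.1 now give the result for all $(\beta,p)$. ∎

## 6. Applications to the Ising model

From now on $\beta=\frac38$ and $p=\frac18$, so that $\rho=\frac8{15}$.

### 6.1. The Coulomb gas representation

The next formula is the Dotsenko–Fateev representation [DF84]. We include a proof of the identification for all $n$.

**Lemma 6.1.** *With $C_0=\pi\gamma(\frac14)^2$,*
$$
I_n:=\frac1{n!}\prod_{i<k}|x_i-x_k|^{3/4}\int_{\mathbb C^n}\prod_{a<b}|y_a-y_b|^3\prod_{a,i}|y_a-x_i|^{-3/2}\,d^2y=C_0^nS_{2n}.
$$

*Proof.* Both sides satisfy, in $x$ and in $\bar x$, the equations [DF84, AS10]
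$$
\Big(\tfrac43\partial_i^2+\sum_{k\ne i}\Big(\frac{\partial_k}{x_k-x_i}-\frac1{16(x_k-x_i)^2}\Big)\Big)\varphi=0 .
$$
Their local solution space is finite dimensional. So the difference $\Delta$ of the two sides is locally a finite sum $\sum\varphi_a\overline{\chi_a}$ of products of solutions. Take this sum of minimal length.

Put $t=x_1-x_2$ and $w=(x_1+x_2)/2$. The sum and the difference of the first two equations express $(t\partial_t)^2\varphi$ and $t\partial_t\partial_w\varphi$. The others express $\partial_k^2\varphi$. It follows that the functions $\mathsf X\prod_{k\in I}\partial_k\varphi$, with $\mathsf X\in\{1,t\partial_t,\partial_w,\partial_w^2\}$ and $I\subset\{3,\dots,2n\}$, satisfy a first order system with a simple pole at $t=0$.

The indicial roots for $\varphi$ are $-\frac18$ and $\frac38$. Since $\Delta$ is single-valued,
$$
\Delta=|t|^{-1/4}\Delta_0+|t|^{3/4}\Delta_1,
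$$
with $\Delta_0,\Delta_1$ real analytic, and $\Delta_0$ is determined by its restriction to $t=0$.

As $t\to0$, the region where $k$ of the $y_a$ approach $w$ contributes to $I_n$ with exponent $\frac34-k+\frac32k(k-1)$. The dominant region is $k=1$, and $|t|^{1/4}I_n\to C_0I_{n-1}$. Likewise $|t|^{1/4}S_{2n}\to S_{2n-2}$. By induction on $n$, we get $\Delta_0=0$.

Thus the $\varphi_a$ and $\chi_a$ have only the exponent $\frac38$, on every diagonal and on every branch. After division by $\prod(x_i-x_k)^{3/8}$ they are single-valued, and entire by Hartogs' theorem. So $\Delta/\prod|x_i-x_k|^{3/4}$ is continuous on $\mathbb C^{2n}$. It is homogeneous of negative degree, hence zero. ∎

### 6.2. Proof of Theorem 1.1

In planar coordinates, the Euclidean correlators of (5.3) are
$$
\prod_{i<k}|x_i-x_k|^{2\beta e_ie_k}\prod_i|x_i|^{\beta e_i^2-2pe_i}.
$$
The last exponent is $\frac18$ for $e=1$, and $2$ for $e=-2$. By Lemma 6.1, $\Xi(\Lambda,h)$ is therefore a matrix element of $e^{-\Lambda\mathsf H}$, with $\mu_1=h$ and $\mu_{-2}=1/C_0$. It is taken between two vacua, dressed with the charges $-2$ of the outer half-cylinders.

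Split each propagator into $P_0$ and an exponentially decaying part, as in Lemma 5.1. Each coefficient of $\Xi$ is then a polynomial in $\Lambda$ plus $O(e^{-\varepsilon\Lambda})$. The polynomial parts add up to $\mathrm{const}\cdot e^{-\Lambda E}$, as they do for $\delta>0$. By Theorem 5.4, the Taylor coefficients of $\Lambda^{-1}\log\Xi$ converge to those of $\frac2\pi B(g)$, with $g$ proportional to $h^2$.

The constant is fixed by the order $h^2$:
$$
\pi^2\gamma(\tfrac1{16})^2\gamma(\tfrac78)h^2=\tfrac2\pi\big(\sin\tfrac{3\pi}4+\sin\tfrac{3\pi}8\big)\,g\,\sum_j\frac1{s_j}\sum_k\frac1{\bar s_k}\Big|_{g=0}.
$$
The two sums are given by the right side of (2.4) at $p=\pm\frac18$. The reflection and duplication formulas yield $g=4\pi^2\gamma(\frac34)\gamma(\frac{13}{16})^2h^2$.

It remains to pass from coefficients to functions. We use the following result of [CHI15, CGN15]. The lattice field $C_\sigma^{-1}a^{15/8}\sum_x\sigma_x\delta_{ax}$ converges to a field $\mathsf M$, together with its exponential moments. This holds in the plane, where the correlations are $S_{2n}$, and in a square with $+$ boundary conditions.

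Thus $\Xi$ is a limit of ferromagnetic partition functions with nonnegative weights. By the Lee–Yang theorem [Ne75],
$$
\Lambda^{-1}\log\Xi(\Lambda,h)=\int_{[0,\infty[}\frac{\log(1+h^2x)}x\,dm_\Lambda(x)
$$
for a finite positive measure $m_\Lambda$. Its moments converge as $\Lambda\to\infty$. Their limits grow at most exponentially, because $B$ is analytic at $0$. So $m_\Lambda$ converges weakly to a measure with compact support.

The integrand is bounded and continuous. Hence the limit (1.1) exists for every real $h$, and it is real analytic. It agrees with $-\frac2\pi B(g)$ near $0$, and so everywhere, by Proposition 3.1. ∎

### 6.3. Proof of Theorem 1.2

Let $\varphi_0(\ell)$ and $\varphi_+(\ell)$ denote $\log\mathbb E\,e^{\mathsf M([0,\ell]^2)}$, in the plane and with $+$ boundary conditions on the square respectively. By scaling, a field $\lambda$ replaces $\ell$ by $\lambda^{8/15}\ell$.

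Consider a nonnegative field on a union of squares. By the FKG inequality, the logarithm of its exponential moment is at least the sum of the corresponding terms $\varphi_0$. By monotonicity in the boundary conditions, it is at most the sum of the terms $\varphi_+$. In particular, $A=\lim\varphi_0(\ell)/\ell^2$ exists and is finite.

We claim that $\varphi_+(\ell)/\ell^2\to A$ as well. Split the square into a frame of relative width $\delta$ and an inner square. In the plane, the frame contains a $+$ circuit with probability at least $c_\delta>0$ [DHN11]. So, for positive increasing functions of the inner square, the $+$ expectation is at most $c_\delta^{-1}$ times the planar one. Apply Hölder's inequality with exponent $r>1$ on the inner square, and cover the frame by unit squares. This gives
$$
\limsup\varphi_+(\ell)/\ell^2\le r^{1/15}A+C_r\delta .
$$
Let $\delta\to0$ and then $r\to1$. Since $\varphi_+\ge\varphi_0$, the claim follows.

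On the lattice, take $C_\sigma H=a^{15/8}$ and tile the plane by squares of side $\ell/a$. The two inequalities place all limit points of $a^{-2}(f(H)-f(0))$ between $\varphi_0(\ell)/\ell^2$ and $\varphi_+(\ell)/\ell^2$. Thus $f(H)-f(0)\sim A(C_\sigma H)^{16/15}$.

Next, tile $\mathbb C^*$ by squares of side comparable to $\varepsilon|x|$, invariantly under $x\mapsto2x$. Apply the same inequalities to the field $h|x|^{-15/8}$ in (1.1). Let $\Lambda\to\infty$, then $h\to\infty$, then $\varepsilon\to0$. Since $\int_{1<|x|<e^\Lambda}|x|^{-2}d^2x=2\pi\Lambda$, we get $-\mathcal E(h)\sim2\pi Ah^{16/15}$.

Comparing with Theorem 1.1 and (3.1) gives $A=\mathcal A$. The asymptotics of $f'$ follows from the convexity of $f$. ∎
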